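\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\htop}{h_{\rm top}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[MME for planar billiards]{Existence of MME for planar billiards\\ with corners, cusps and focusing walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Newhouse, every $C^\infty$ map of a compact manifold has a measure of maximal entropy (MME). We study the same question for the collision map of a planar billiard. Consider a table bounded by finitely many segments and algebraic arcs of non-vanishing curvature, with arbitrary corners and cusps. If the curvature does not take both signs, we prove that an MME exists, with no assumption of hyperbolicity or genericity. If it takes both signs, an MME exists as soon as the topological entropy exceeds $\log 2$. For analytic walls, the topological entropy is shown to be finite, and the defect of upper semi-continuity of the entropy is bounded by the mass of the tangential collisions. Analyticity cannot be dropped: we construct a $C^\infty$ annular table, with non-vanishing curvature, whose topological entropy is infinite.
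\end{abstract}
\maketitle

\section{Introduction}

\subsection{Maximal measures for smooth maps}
The topological entropy of a continuous map of a compact metric space is the supremum of the entropies $h(\nu)$ of its invariant probability measures. A measure achieving this supremum is called a measure of maximal entropy (MME). The simplest way to find one is to show that $\nu\mapsto h(\nu)$ is upper semi-continuous. This is the case for expansive maps, and in particular for subshifts \cite{Wal}.

Without expansivity, the answer depends on smoothness. Misiurewicz \cite{Mis} built $C^r$ diffeomorphisms with no MME, for every finite $r$, by accumulating small horseshoes. Using the work of Yomdin \cite{Yom87}, Newhouse \cite{New} proved that this cannot happen for $C^\infty$ maps: their entropy is upper semi-continuous, so they all have an MME (see also \cite{Buz97}).

\subsection{The case of planar billiards}
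Newhouse's theorem applies to the billiard in a $C^\infty$ convex domain of positive curvature. For other tables it does not, because corners make the collision map discontinuous and tangencies make its derivative unbounded.

Polygons have zero entropy \cite{Kat87,GH}. For tables of positive entropy, existence has been studied for Sinai billiards, that is, for smooth disjoint strictly convex scatterers on a torus, with finite horizon. Baladi and Demers \cite{BD} constructed a unique MME under a condition of sparse recurrence to the singularities. Carrand \cite{Car} gave a direct proof of existence without this condition, and Climenhaga and Day \cite{CD} obtained both existence and uniqueness. A recent survey is \cite{DL}. Outside this class, the results we know of are estimates on the entropy, for semi-dispersing tables \cite{Che,BFK} and for the stadium \cite{MZ,CT}, and statements on adapted measures \cite{LOP}, which do not provide an MME. We know of no existence theorem allowing corners, cusps or general focusing walls.

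Our starting point is the idea of \cite{Car}. One accepts that a limit of invariant measures may charge the singularities, and one shows that this part of the limit carries no entropy. For Sinai billiards, this part sits on grazing periodic orbits, near which the complexity is linear. Hyperbolicity enters twice there: it makes singular measures atomic, and it makes the natural partition generating. Both facts fail for the tables considered here. We replace the first by a count of itineraries which rests on the invertibility of the map, and the second by an estimate of Yomdin type which tolerates square-root singularities. No result of \cite{Car} is used in the proofs.

\subsection{Precise statement of results}
A \emph{table} is a compact connected domain $Q\subset\bR^2$ bounded by finitely many disjoint Jordan curves. The boundary is cut into finitely many closed regular $C^\infty$ arcs, the \emph{walls}, whose endpoints are the \emph{corners}. The angles at the corners are arbitrary in $[0,2\pi]$. Each wall is either a segment, or \emph{curved}, meaning that its curvature vanishes nowhere. A curved wall is \emph{focusing} if it bends towards $Q$, like the boundary of a circular table, and \emph{dispersing} otherwise. After subdividing, we assume that each wall turns by less than $\pi$. The table is \emph{analytic} if its walls are real-analytic, endpoints included. It is \emph{algebraic} if, in addition, each wall lies on an algebraic curve.

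A collision is \emph{regular} if it is transversal and does not occur at a corner. An orbit is regular if it is a bi-infinite sequence of regular collisions, with no other contact with $\partial Q$. The collision map $T$ is a bijection of the set of collisions whose orbit is regular, and by a $T$-invariant measure we mean an invariant probability measure on this set. The Liouville measure is one of them \cite{CM}.

We record a collision as a pair $(w,\ell)$, where $w$ is the wall and $\ell$ the oriented outgoing line. Let $M$ be the surface formed by all pairs (wall, oriented line). Let $\cX$ be the closure in $M^{\bZ}$ of the set of regular orbits. It is compact and invariant under the shift $\sigma$. We write its points as $x=(x_i)$ with $x_i=(w_i,\ell_i)$, and we denote by $\cM(\cX)$ the compact set of $\sigma$-invariant probability measures. The $T$-invariant measures are exactly the elements of $\cM(\cX)$ carried by regular orbits. We call $\nu\in\cM(\cX)$ \emph{singular} if it gives zero mass to the regular orbits.

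Let $\htop$ be the topological entropy of $\sigma$ on $\cX$. An MME of $T$ is a $T$-invariant measure of entropy $\htop$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $Q$ be an algebraic table which has no dispersing wall, or no focusing wall. Then the entropy is finite and upper semi-continuous on $\cM(\cX)$, and $T$ has an ergodic MME.
\end{theorem}

The first case contains lemons, mushrooms, circular and elliptical stadia, and more generally every table made of segments and focusing arcs of conics. Such tables may have elliptic islands and curves of periodic points. The second case contains all the semi-dispersing algebraic tables, such as a polygon with circular obstacles, or the region between three mutually tangent discs.

For tables with walls of both kinds, we introduce the closed set of tangential collisions
\[
\cT=\{x\in\cX \mid w_1 \text{ is curved},\ w_1\neq w_0,\ \ell_0 \text{ is tangent to } w_1\},
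\]
and their maximal frequency $s_*=\max_{\nu\in\cM(\cX)}\nu(\cT)\in[0,1]$.

\begin{theorem}\label{thm:general}
Let $Q$ be a table.

\noindent i) If $Q$ is analytic, then $\htop<\infty$, and $\limsup_{\nu'\to\nu}h(\nu')\leqslant h(\nu)+\nu(\cT)\log2$ for every $\nu\in\cM(\cX)$.

\noindent ii) If $Q$ is algebraic, then every singular measure has zero entropy. Hence $\htop$ is the supremum of the entropies of the $T$-invariant measures.

\noindent iii) If $Q$ is algebraic, and if $s_*=0$ or $\htop>s_*\log2$, then $T$ has an ergodic MME. In particular, this holds whenever $\htop>\log 2$.
\end{theorem}

The condition in \textit{iii)} is an analogue of the sparse recurrence of \cite{BD}. Our last result shows that the theory of Yomdin and Newhouse does not extend to $C^\infty$ tables.

\begin{theorem}\label{thm:example}
There is a table, bounded by a $C^\infty$ convex curve of positive curvature and by one circular obstacle, for which the entropies of the $T$-invariant measures are unbounded. The topological entropy of its billiard flow is infinite as well.
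\end{theorem}

Chernov \cite{Che} found infinite entropy for the collision map on a torus, as a consequence of unbounded free flights. In Theorem~\ref{thm:example} the table is bounded, and the cause is a single grazing periodic orbit.

Parts \textit{i)} and \textit{ii)} of Theorem~\ref{thm:general} follow from Propositions~\ref{prop:defect} and~\ref{prop:zero} respectively. Part \textit{iii)} and Theorem~\ref{thm:main} are proved in Section~\ref{sect:existence}, and Theorem~\ref{thm:example} in Appendix~\ref{sect:example}.

\begin{remark}
We do not settle existence for algebraic tables with walls of both kinds when $0<\htop\leqslant s_*\log2$. Walls with isolated points of zero curvature are not treated, and neither is uniqueness.
\end{remark}

\section{The closure of the set of orbits}\label{sect:closure}

In this section we describe how $x_1$ depends on $x_0$ for $x\in\cX$. An oriented line is written $\ell=\{q\mid\det(v,q)=p\}$, where $v$ is its unit direction. A wall $w$ is parametrized by arc length, as $t\mapsto\gamma_w(t)$, and $n_w(t)$ is its unit normal pointing into $Q$.

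A curved wall is the graph of a strictly convex function. A line therefore meets it at most twice, and if it does so twice, the two crossings are transversal and in opposite senses. Thus the map sending $(t,v)$ to the line through $\gamma_w(t)$ with direction $v$ is injective on each of the compact sets $\{\pm\langle v,n_w(t)\rangle\geqslant0\}$. This has two consequences. First, the position $t_i$ of the $i$-th collision extends to a continuous function of $x_i$ on $\cX$, when $w_i$ is curved. We set $t_i=0$ when $w_i$ is a segment, and
\[
y_i=(t_i,p_i,v_i)\in\bR^4 .
\]
Second, the reflection in $w$ is continuous and injective on the compact set of lines which arrive on $w$, tangent lines included. For a segment, the reflection is defined on all lines, and is linear in $(p,v)$.

For two walls $w,w'$, let $P_{w,w'}\subset M$ be the set of regular collisions on $w$ whose next contact with $\partial Q$ is a regular collision on $w'$. These sets, the \emph{pieces}, are open, bounded and pairwise disjoint. By time reversal, their images are open and pairwise disjoint too. By the above, $T|_P$ extends to a homeomorphism $T_P:\overline P\to\overline{TP}$ for each piece $P$. If $x\in\cX$ and $P_i=P_{w_i,w_{i+1}}$, then $x_i\in\overline{P_i}$ and $x_{i+1}=T_{P_i}x_i$. The point $x$ is a regular orbit if and only if no $x_i$ belongs to $\partial P_i$.

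For $\delta>0$, let $\cT_\delta$ be the closed set of $x\in\cX$ such that $w_1$ is curved, $w_1\ne w_0$, and $|\langle v_0,n_{w_1}(t_1)\rangle|\leqslant\delta$. These sets decrease to $\cT$ as $\delta\to0$. We use the maximum norm on $\bC^4$.

\begin{lemma}\label{lemma:local}
Let $Q$ be analytic and $\delta>0$. There are $\rho>0$ and $\Lambda>1$ with the following property. For each $x\in\cX$ there are holomorphic maps $G,\tilde G$ (with values in $\bC^4$) and $D$ (with values in $\bC$), defined on the polydisc $\{|y-y_0|<\rho\}$ and bounded by $\Lambda$, such that:

\noindent i) if $x'\in\cX$ satisfies $w'_i=w_i$ and $|y'_i-y_i|<\rho$ for $i=0,1$, then
\[
y'_1=G(y'_0)+\zeta\,\tilde G(y'_0)\quad\text{for some $\zeta=\zeta(x')$ with }\zeta^2=D(y'_0),\ |\zeta|\leqslant1;
\]
ii) $\tilde G=0$ if $x\notin\cT_\delta$.
\end{lemma}

\begin{proof}
By compactness, it suffices to find such a formula near each pair $(x_0,x_1)$, with $\tilde G=0$ and $\zeta=D=0$ when $x\notin\cT$. The neighbourhoods used at points of $\cT$ are taken inside $\cT_\delta$.

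If $w_1$ is a segment, then $y_1$ is linear in $y_0$. Assume that $w_1$ is curved and write $\gamma=\gamma_{w_1}$. Then $y_1$ is an analytic function of $(y_0,t_1)$, so we only have to express $t_1$.

If $w_1=w_0$, then $t_1$ is a root of
\[
t\mapsto\det\Big(v_0,\frac{\gamma(t)-\gamma(t_0)}{t-t_0}\Big),
\]
which is analytic in $(t,y_0)$. This root is simple. Indeed, if $t_1\neq t_0$ the chord is transversal to the wall. If $t_1=t_0$, then $v_0=\pm\gamma'(t_0)$ and the derivative is $\frac12\det(v_0,\gamma''(t_0))\neq0$. The implicit function theorem applies.

If $w_1\neq w_0$, then $t_1$ is a root of $\det(v_0,\gamma(t))-p_0$. It is simple if $x\notin\cT$, and exactly double if $x\in\cT$. In the second case, the Weierstrass preparation theorem writes the nearby roots as $b(y'_0)+\zeta$, where $\zeta^2=D(y'_0)$ and $b,D$ are holomorphic. We obtain $G$ and $\zeta\tilde G$ as the even and odd parts of $y'_1$ with respect to $\zeta$.
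\end{proof}

\section{Singular measures have zero entropy}\label{sect:singular}

In this section the table is algebraic, so that the pieces and the maps $T_P$ are semi-algebraic in the coordinates $(p,v)$. We prove the following.

\begin{proposition}\label{prop:zero}
Every singular $\nu\in\cM(\cX)$ satisfies $h(\nu)=0$.
\end{proposition}

The orbits seen by $\nu$ return with positive frequency to a fixed curve of $M$. Along that curve, an invertible surface map behaves like an interval exchange, whose complexity is linear. Arguments of this kind go back to the study of polygons \cite{Kat87,GH}, and the count by vertices below is close in spirit to \cite{CHT}.

Cut $M$ into cells by a finite grid of curves $p=\mathrm{const}$ and $v=\mathrm{const}$. Let $\cP$ be the family of the intersections of a piece with an open cell. Let $S\subset M$ be a compact semi-algebraic curve, without isolated points, which contains $\partial P$ for all $P\in\cP$. For a word $a=(P_0,\dots,P_{n-1})$ in $\cP$, put $T_a=T_{P_{n-1}}\circ\dots\circ T_{P_0}$. This is a continuous injective map on its natural compact domain. Let $Z_a$ be the open set of points whose $i$-th iterate lies in $P_i$ for $0\leqslant i<n$.

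For $K\geqslant1$, we say that $a$ is \emph{$K$-recurrent} if there is $z\in\overline{Z_a}$ whose orbit $z_0=z,z_1,\dots,z_n$ under the maps $T_{P_i}$ visits $S$ at times $0$ and $n$, two consecutive visits being at most $K$ steps apart.

\begin{lemma}\label{lemma:count}
There is $C>1$ such that, for all $K,n\geqslant1$, at most $(n+1)C^K$ words of length $n$ are $K$-recurrent.
\end{lemma}

\begin{proof}
A \emph{flag} is the germ at $0$ of a semi-algebraic arc $c:(0,\ve)\to M$ with a limit $c(0^+)$, together with one of its two sides. The point $c(0^+)$ is its \emph{centre}. The flag \emph{lies in} an open set $A$ if, for all small $t$, the set $A$ contains a one-sided neighbourhood of $c(t)$ on the chosen side. It \emph{runs along} $S$ if its arc is contained in $S$.

The homeomorphism $T_P$ maps the flags lying in $P$ bijectively to those lying in $TP$. Thus a flag lying in $Z_a$ has an orbit $F_0,\dots,F_n$, and we call $a$ its itinerary. The elements of $\cP$ are disjoint, and so are their images. Hence, for given $n$, \emph{the time $j$ and the flag $F_j$ determine $a$}.

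\smallskip
\noindent\textit{Step 1: vertices.} Fix a finite set $V_0\subset S$ such that $S\smallsetminus V_0$ is a one-dimensional submanifold made of finitely many open arcs. We claim that there is a set $V$, with $V_0\subset V\subset S$ and $\#V\leqslant C^K$, such that
\begin{equation}\label{eq:V}
\begin{minipage}{0.82\textwidth}
for every word $b$ of length at most $K$, each arc of $S\smallsetminus V$ is disjoint from $T_b^{-1}V_0$, and is contained in or disjoint from each of the sets $T_b^{-1}S$ and $T_bS$.
\end{minipage}
\end{equation}
Indeed, consider the intersection of one of these three sets with an arc of $S\smallsetminus V_0$. It is the projection of a set of orbit segments, defined by $O(K)$ polynomial sign conditions of bounded degree in $O(K)$ variables. A subset of $\bR^k$ defined by sign conditions on $m$ polynomials of degree at most $d$ has at most $\sum_{j\leqslant k}\binom mj4^j\,d(2d-1)^{k-1}$ connected components \cite{BPR}. So the intersection is a union of at most $C_1^K$ points and intervals. We add all their endpoints to $V_0$. As $T_b^{-1}V_0$ is finite, and as there are at most $K(\#\cP)^K$ words $b$, the claim follows.

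Fix an arc $I$ of $S\smallsetminus V$ and one of its sides. Then all the flags along $I$ on this side have the same itinerary, as long as it is defined and for at most $K$ steps. To see this, suppose that they share the itinerary $b$, which may be empty. By \eqref{eq:V}, the arc $T_bI$ is either disjoint from $S$ or contained in $S\smallsetminus V_0$. In both cases, its chosen side lies in a single component of $M\smallsetminus S$. This component is contained in one element of $\cP$ or meets none of them, which gives the next letter.

\smallskip
\noindent\textit{Step 2: a flag along $S$.} Let $a$ be $K$-recurrent, let $z$ be as in the definition, and let $J$ be the set of its visit times. We find a flag $F_0$ with centre $z$, lying in $Z_a$, such that some $F_j$ runs along $S$.

If $Z_a$ contains a punctured neighbourhood of $z$, any flag along $S$ at $z$ will do. Otherwise, by the local conic structure of semi-algebraic sets \cite[\S9.3]{BCR}, some flag with centre $z$ lies in $Z_a$ and has its arc in $\partial Z_a$. Each point of this arc has an iterate in some $\partial P_j\subset S$. By semi-algebraicity, one $j$ works for the whole germ. In both cases $j\in J$.

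\smallskip
\noindent\textit{Step 3: moving the flag to a vertex.} We show that $a$ is the itinerary of a flag which, at some time, runs along $S$ with its centre in $V$.

Suppose that $F_j$ runs along $S$ and that $z_j\notin V$. By \eqref{eq:V}, the flag also runs along $S$ at the next visit and at the previous one. Repeating this, either we reach a centre in $V$ and we are done, or for every $j\in J$ the flag $F_j$ runs along an arc $I_j$ of $S\smallsetminus V$ containing $z_j$.

Consider the second case. Let $j<j'$ be consecutive visits, and $b=(P_j,\dots,P_{j'-1})$. By Step~1, all the flags along $I_j$ on the side of $F_j$ have itinerary $b$, and $T_b$ embeds $I_j$ in $S\smallsetminus V_0$. Therefore the set of points of $I_0$ whose $j$-th iterate lies in $I_j$ for all $j\in J$ is open. Let $I$ be its component containing $z$. Take the flag centred at an endpoint of $I$, pointing into $I$, on the side of $F_0$. Its itinerary is $a$, and it runs along $S$ at all times of $J$. By the maximality of $I$, at one of these times $j$ its centre is not in $I_j$. It is then an endpoint of $I_j$, and so belongs to $V$.

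\smallskip
There are $O(\#V)$ flags running along $S$ with centre in $V$, and $n+1$ possible times. The lemma follows after increasing $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
We may assume that $\nu$ is ergodic. Choose a grid such that $\nu$-almost no $x_0$ lies on it. Let $\cQ$ be the partition of $\cX$ given by $w_0$, $w_1$ and the cell of $x_0$. Its atoms are indexed by $\cP$. Finer and finer grids give partitions which generate, so it is enough to show that $h(\nu,\cQ)=0$.

Since $\nu$ is singular, $\nu(x_0\in S)>0$. Almost every orbit is thus cut into finite \emph{gaps} by its visits to $S$. Given a small $\ve>0$, choose $K$ so that the time $0$ lies in a gap longer than $K$ with probability less than $\ve$. For almost every $x$ and all large $n$, the interval $[0,n)$ is then the union of a \emph{remainder} of at most $\ve n$ times, and of \emph{stretches}, which are maximal unions of consecutive gaps of length at most $K$. Two stretches are separated by a long gap, so there are $m\leqslant2\ve n/K$ of them.

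As $x$ is a limit of regular orbits and avoids the grid, the word $a$ read along a stretch starting at time $i$ satisfies $x_i\in\overline{Z_a}$. Hence $a$ is $K$-recurrent.

We now count the $\cQ$-names of length $n$ of such points. There are $\exp(O(\ve\log\ve^{-1})n)$ choices for the remainder, which determines the stretches, and at most $(\#\cP)^{\ve n}$ choices for the letters in it. If the stretches have lengths $n_1,\dots,n_m$, Lemma~\ref{lemma:count} bounds the number of choices for the other letters by
\[
\prod_{k=1}^m(n_k+1)C^K\leqslant\Big(1+\frac nm\Big)^mC^{2\ve n}\leqslant\exp\big(O(\ve\log\ve^{-1})n\big).
\]
The implied constants do not depend on $K$. By the Shannon--McMillan--Breiman theorem, $h(\nu,\cQ)=O(\ve\log\ve^{-1})$, and $\ve$ is arbitrary.
\end{proof}

\section{Bound on the defect of upper semi-continuity}\label{sect:defect}

In this section the table is only assumed to be analytic.

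\begin{proposition}\label{prop:defect}
We have $\htop<\infty$. If $\nu_k\to\nu$ in $\cM(\cX)$, then
\[
\limsup_{k\to\infty}h(\nu_k)\leqslant h(\nu)+\nu(\cT)\log2 .
\]
\end{proposition}

We need to count the orbits which stay close to a given one. For analytic maps without singularities, this is done in \cite{Yom91,BLY} by reparametrizations built on Taylor approximation. We also truncate Taylor series at each step, but we apply this to functions, and we conclude by linear algebra. A square root then costs a factor $2$ in the dimension, however close to tangent the collision is.

For $x\in\cX$, let $B(x,n,r)$ be the set of $x'\in\cX$ such that $w'_i=w_i$ and $|y'_i-y_i|\leqslant r$ for $0\leqslant i\leqslant n$. A subset of $B(x,n,r)$ is \emph{$\ve$-separated} if any two of its points $x',x''$ satisfy $|y'_i-y''_i|>\ve$ for some $0\leqslant i\leqslant n$.

\begin{lemma}\label{lemma:tail}
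Fix $\delta>0$. There is a function $\kappa(r)$, tending to $0$ with $r$, such that for every small $r$ and every $\ve>0$ there is $C$ with the following property. For all $x\in\cX$ and $n\geqslant1$, every $\ve$-separated set $Z\subset B(x,n,r)$ satisfies
\[
\#Z\leqslant Cn^8\,e^{\kappa(r)n}\,2^m,\qquad\text{where } m=\#\{0\leqslant i<n\mid\sigma^ix\in\cT_\delta\}.
\]
\end{lemma}

\begin{proof}
Take $\rho$ and $\Lambda$ from Lemma~\ref{lemma:local}, and $r<\rho/e$. Write $B=B(x,n,r)$, and let $\Delta_i$ be the polydisc of radius $\rho$ centred at $y_i$. Applying Lemma~\ref{lemma:local} to $\sigma^ix$ gives maps $G_i,\tilde G_i,D_i$ on $\Delta_i$, and a function $\zeta_i$ on $B$. Let $N\geqslant1$ be a parameter.

\smallskip
\noindent\textit{Step 1: going back one collision.} Let $f$ be holomorphic on $\Delta_{i+1}$, with $|f|\leqslant e^A$ and $A\geqslant0$. By the Cauchy estimates on complex lines, its homogeneous part of degree $k$ at $y_{i+1}$ is bounded by $e^A(|y-y_{i+1}|/\rho)^k$. Let $f_d$ be the sum of the parts of degree less than
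\[
d=\Big\lceil\frac{A+N+1}{\log(\rho/r)}\Big\rceil .
\]
Then $|f-f_d|\leqslant e^{-N}$ on $\{|y-y_{i+1}|\leqslant r\}$. Moreover, the function $g(y,\zeta)=f_d(G_i(y)+\zeta\tilde G_i(y))$ is bounded by $e^A\Lambda_1^d$ for $y\in\Delta_i$ and $|\zeta|^2\leqslant\Lambda$, where $\Lambda_1>1$ depends only on $Q$ and $\delta$.

Write $g=g_0(y,\zeta^2)+\zeta g_1(y,\zeta^2)$. By the maximum principle, $g_0$ and $g_1$ satisfy the same bound as $g$. The functions $f^{(k)}(y)=g_k(y,D_i(y))$ are holomorphic on $\Delta_i$, and
\begin{equation}\label{eq:step}
\big|f(y'_{i+1})-f^{(0)}(y'_i)-\zeta_i(x')f^{(1)}(y'_i)\big|\leqslant e^{-N}\qquad\text{for all }x'\in B.
\end{equation}
We have $f^{(1)}=0$ unless $\sigma^ix\in\cT_\delta$. Finally, $|f^{(k)}|\leqslant e^{A'}$, where
\begin{equation}\label{eq:growth}
A'+N+1=(1+\kappa_1)(A+N+1)+\log\Lambda_1,\qquad\kappa_1=\frac{\log\Lambda_1}{\log(\rho/r)} .
\end{equation}

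\smallskip
\noindent\textit{Step 2: peak functions.} For $z\in Z$, let $y_i(z)$ be its coordinates, and set
\[
\varphi_{z,i}(y)=\exp\Big(-\frac N{\ve^2}\sum_{k=1}^4\big(y^k-y_i^k(z)\big)^2\Big),\qquad\Phi_z(x')=\prod_{i=0}^n\varphi_{z,i}(y'_i).
\]
Then $\Phi_z(z)=1$, and $0\leqslant\Phi_z(z')\leqslant e^{-N}$ for every other $z'\in Z$. Each $\varphi_{z,i}$ is entire, is at most $1$ at real points, and is bounded by $e^{C_\ve N}$ on $\Delta_i$. Here and below, $C_\ve$ denotes constants independent of $x$, $n$ and $N$.

Apply Step~1 to $\varphi_{z,n}$ and multiply the resulting functions by $\varphi_{z,n-1}$. Apply Step~1 to each product, and continue down to time $0$. On $B$, this approximates $\Phi_z$ by
\[
\sum_E\Big(\prod_{i\in E}\zeta_i\Big)f_E(y'_0),
\]
where $E$ ranges over the $2^m$ subsets of $\{i<n\mid\sigma^ix\in\cT_\delta\}$. By \eqref{eq:growth}, each $f_E$ is holomorphic on $\Delta_0$ and bounded by $\exp(C_\ve Nn(1+\kappa_1)^n)$. One more truncation replaces each $f_E$ by a polynomial of degree less than $d_0=C_\ve Nn(1+\kappa_1)^n$, with an error at most $e^{-N}$.

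Each of the $n+1$ stages involves at most $2^n$ functions. The errors \eqref{eq:step} are only multiplied by values of the $\zeta_i$ and of the $\varphi_{z,i}$ on $B$, which have modulus at most $1$. Hence $\Phi_z$ is within $(n+1)2^ne^{-N}$ on $B$ of a function $\Psi_z$, and all the $\Psi_z$ belong to one vector space of dimension at most $2^md_0^4$.

\smallskip
\noindent\textit{Step 3: rank.} The $y_i$ are bounded, so $\#Z\leqslant C_\ve^{\,n}$. We can therefore choose $N=C_\ve n$ such that $\#Z\cdot(1+(n+1)2^n)e^{-N}<1$. The matrix $(\Psi_z(z'))_{z,z'\in Z}$ is then strictly diagonally dominant, hence invertible. So the $\Psi_z$ are linearly independent, and $\#Z\leqslant2^md_0^4$. This is the claim, with $\kappa=4\kappa_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:defect}]
Fix $\delta$ and a small $r$. Let $\cQ$ be a finite Borel partition of $\cX$ such that, on each atom, $w_0$ is constant and $y_0$ varies by at most $r$. We claim that
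\begin{equation}\label{eq:entropy}
h(\mu)\leqslant h(\mu,\cQ)+\kappa(r)+\mu(\cT_\delta)\log2\qquad\text{for all }\mu\in\cM(\cX).
\end{equation}
By the ergodic decomposition, we may assume that $\mu$ is ergodic. Katok's formula \cite[Theorem~1.1]{Kat80} states that $h(\mu)$ is the limit, as $\ve\to0$, of the exponential growth rate of the number of Bowen $(n,\ve)$-balls needed to cover a set of measure $1/2$.

By the theorems of Shannon--McMillan--Breiman and Birkhoff, such a set is covered by $e^{n(h(\mu,\cQ)+o(1))}$ atoms of $\bigvee_{i=0}^n\sigma^{-i}\cQ$, each containing a point $x$ for which $m\leqslant n(\mu(\cT_\delta)+o(1))$. The atom of $x$ is contained in $B(x,n,r)$. A maximal $\ve$-separated subset of $B(x,n,r)$ approximates all its points within $\ve$ at the times $0,\dots,n$. This gives a cover by Bowen balls for the product metric, after discarding a bounded number of times at both ends. Lemma~\ref{lemma:tail} now yields \eqref{eq:entropy}.

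By \eqref{eq:entropy} and the variational principle, $\htop\leqslant\log\#\cQ+\kappa(r)+\log2$. Next, let $\nu_k\to\nu$, and choose $\cQ$ whose atoms have $\nu$-null boundaries. Then $\limsup h(\nu_k,\cQ)\leqslant h(\nu,\cQ)\leqslant h(\nu)$. Since $\cT_\delta$ is closed, $\limsup\nu_k(\cT_\delta)\leqslant\nu(\cT_\delta)$. We apply \eqref{eq:entropy} to $\nu_k$, and let $k\to\infty$, then $r\to0$, then $\delta\to0$.
\end{proof}

\section{Existence of MME}\label{sect:existence}

We first prove upper semi-continuity when the curvature does not change sign, treating the two signs separately. The existence statements come last.

\subsection{Tables without dispersing walls}
Here the tangential collisions are negligible.

\begin{lemma}\label{lemma:focusing}
If $Q$ has no dispersing wall, then $s_*=0$.
\end{lemma}

\begin{proof}
First, no focusing wall ends at a corner of angle $0$. Indeed, near such a corner $Q$ would be a region $\{f(\xi)\leqslant\eta\leqslant g(\xi),\ \xi\geqslant0\}$, where $f$ and $g$ vanish to first order at $0$. The signs of the curvatures give $f''>0\geqslant g''$, which is absurd. Consequently, every short enough chord of a focusing wall lies in the interior of $Q$, apart from its endpoints.

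Let $x\in\cT$, and consider a regular orbit close to $x$. At time $1$ it hits the focusing wall $w_1$ at a small angle $\theta$. Its incoming line crosses a fixed smooth extension of $w_1$ at a second point, at distance $O(\theta)$ behind the collision. If this point were on $w_1$, it would be the previous contact with $\partial Q$. Since $w_0\neq w_1$, the collision therefore occurs within $O(\theta)$ of an endpoint of $w_1$, and the particle moves away from that endpoint.

For any fixed $j$ and small enough $\theta$, the next $j$ flights are then short chords of $w_1$. Passing to the limit, $w_i=w_1$ for all $i\geqslant1$. Thus the orbit of $x$ never returns to $\cT$, and the Poincar\'e recurrence theorem gives $\nu(\cT)=0$ for all $\nu\in\cM(\cX)$.
\end{proof}

\subsection{Tables without focusing walls}
Here the sequence of walls carries all the entropy. Let $\pi(x)=(w_i)_{i\in\bZ}$. This is a continuous factor map from $\cX$ onto a subshift. The monotone quantity used below expresses the classical convexity of semi-dispersing billiards (see \cite{BFK,CM}).

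\begin{lemma}\label{lemma:dispersing}
If $Q$ is algebraic and has no focusing wall, then $h(\nu)=h(\pi_*\nu)$ for all $\nu\in\cM(\cX)$.
\end{lemma}

\begin{proof}
We may assume that $\nu$ is ergodic. If it is singular, both sides vanish by Proposition~\ref{prop:zero}. Assume that it is carried by regular orbits.

Consider two regular orbits with the same sequence of walls. Denote their collision points by $q_i,q'_i$, their outgoing velocities by $v_i,v'_i$, and their flight lengths by $\tau_i,\tau'_i>0$. Set $u_i=\langle q_i-q'_i,v_i-v'_i\rangle$. Let $n,n'$ be the normals at $q_{i+1},q'_{i+1}$. Then $v_{i+1}=v_i+\lambda n$ and $v'_{i+1}=v'_i+\lambda'n'$ with $\lambda,\lambda'>0$, and
\[
u_{i+1}-u_i=\frac{\tau_i+\tau'_i}2\,\|v_i-v'_i\|^2+\lambda\langle q_{i+1}-q'_{i+1},n\rangle+\lambda'\langle q'_{i+1}-q_{i+1},n'\rangle ,
\]
where $\|\cdot\|$ is the Euclidean norm. The last two terms are non-negative, because the wall $w_{i+1}$ is straight or dispersing.

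Integrate this identity against the relatively independent self-joining of $\nu$ over $\pi$. As $u_i$ is bounded and the joining is invariant, the left-hand side has integral zero. Hence $v_i=v'_i$ for all $i$, almost surely. In other words, the velocities are measurable functions of $\pi(x)$.

For such a pair of orbits, $p_{i+1}-p'_{i+1}=-(p_i-p'_i)$. On a segment, this is the formula for the reflection. On a curved wall, equal velocities force equal normals, hence equal collision points, and both sides vanish. So $p_i=(-1)^ip_0+c_i$, where $c_i$ is a function of $\pi(x)$.

Now fix a finite partition of the range of $p_0$ into intervals. Given $\pi(x)$, it has only $O(n)$ names of length $n$. The entropy of $\nu$ relative to $\pi$ is therefore zero, and the Abramov--Rokhlin formula concludes the proof.
\end{proof}

\subsection{Proofs of the existence statements}
Let $Q$ be algebraic. We begin with two observations. If $\htop=0$, any ergodic component of the Liouville measure is an MME. If $\htop>0$ and some $\nu\in\cM(\cX)$ has entropy $\htop<\infty$, then so do almost all its ergodic components. By Proposition~\ref{prop:zero} they are not singular, so they are ergodic MME of $T$. In both proofs, it thus suffices to show that $h$ attains its supremum on $\cM(\cX)$.

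\begin{proof}[Proof of Theorem~\ref{thm:main}]
The entropy is finite by Proposition~\ref{prop:defect}. If there is no dispersing wall, it is upper semi-continuous by the same proposition and Lemma~\ref{lemma:focusing}. If there is no focusing wall, it is upper semi-continuous by Lemma~\ref{lemma:dispersing}, since the entropy of a subshift is. As $\cM(\cX)$ is compact, the supremum is attained.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general} iii)]
If $s_*=0$, the entropy is upper semi-continuous by Proposition~\ref{prop:defect}. Assume that $\htop>s_*\log2$, and take $\nu_k\to\nu$ with $h(\nu_k)\to\htop$. Write $\nu=(1-\alpha)\nu'+\alpha\nu''$, where $\nu'$ is carried by regular orbits and $\nu''$ is singular. We have $\nu'(\cT)=0$ and, by Proposition~\ref{prop:zero}, $h(\nu'')=0$. Proposition~\ref{prop:defect} gives
\[
\htop\leqslant(1-\alpha)h(\nu')+\alpha s_*\log2\leqslant(1-\alpha)\htop+\alpha s_*\log2 .
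\]
Hence $\alpha=0$ and $h(\nu)=\htop$.
\end{proof}

\appendix
\section{A smooth table with infinite entropy}\label{sect:example}

We now prove Theorem~\ref{thm:example}. As in \cite{Mis,New}, small oscillations create small horseshoes. For a $C^\infty$ diffeomorphism these oscillations take too long to become visible. Here they are magnified by repeated square roots, at a doubly exponential rate, near a grazing periodic orbit. The orbits are then found by an argument of anti-integrable type \cite{AA}.

The obstacle is the disc of radius $\varrho=1/4$ centred at $(0,-\varrho)$. The outer boundary will contain two small arcs of the parabolas $A^\pm(a)=(\pm(1-a^2),a)$. The segment from $(-1,0)$ to $(1,0)$ is then a periodic orbit tangent to the obstacle. We call the second coordinate of a point its \emph{height}, and $f\asymp g$ means that $C^{-1}g\leqslant f\leqslant Cg$.

\medskip
\noindent\textit{Step 1: one reflection on the obstacle.} Let $P$ and $P'$ be close to $(-1,0)$ and $(1,0)$ respectively, with heights $u$ and $u'$. Let $\beta,\beta'$ be their angles of elevation, seen from the point $c=(\varrho\sin\psi,\varrho\cos\psi-\varrho)$ of the obstacle. The reflection law at $c$ is
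\[
\beta-\psi=\beta'+\psi .
\]
At the \emph{base point} $P=(-1,0)$, $P'=(1,0)$, $\psi=0$, we have $d\beta=du$ and $d\beta'=du'$. By the implicit function theorem, $\psi$, $\beta$ and $\beta'$ are analytic functions of $(P,P')$.

If $u,u'>0$, the common value $(\beta+\beta')/2$ of the two sides is positive. The path $PcP'$ is then a true trajectory, with a transversal reflection at $c$. If $u'=0$, then $\beta'\asymp\psi^2$ and $|\psi|\asymp|u|$, so that $\beta'\asymp u^2$. The same holds with the roles of $P$ and $P'$ exchanged.

\medskip
\noindent\textit{Step 2: one reflection on a parabola.} Let $P,\tilde P$ be close to $(\mp1,0)$, with heights $u,\tilde u$. Join each of them to $A^\pm(a)$ as in Step~1, and let $b,\tilde b$ be the two angles of elevation of $A^\pm(a)$. The reflection law at $A^\pm(a)$ is
\[
b+\tilde b-2\arctan(2a)=0 .
\]
The derivative of the left-hand side in $a$ equals $-2$ at the base point, and its value at $a=0$ is $\asymp u^2+\tilde u^2$. The solution is therefore an analytic function $a=\Phi(P,\tilde P)$, with
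\begin{equation}\label{eq:Phi}
\Phi(P,\tilde P)\asymp u^2+\tilde u^2 .
\end{equation}
In particular, $d\Phi$ vanishes at the base point.

\medskip
\noindent\textit{Step 3: long passages.} Put $A_i=A^+(a_i)$ for odd $i$ and $A_i=A^-(a_i)$ for even $i$. Given $P,\tilde P$ close to $(-1,0)$, we consider two problems:
\begin{align*}
(\mathrm{I}_\infty)&\quad A_0=P,\qquad a_i=\Phi(A_{i-1},A_{i+1})\ \text{ for } i\geqslant1;\\
(\mathrm{I}_n)&\quad A_0=P,\quad A_{2n}=\tilde P,\qquad a_i=\Phi(A_{i-1},A_{i+1})\ \text{ for } 0<i<2n.
\end{align*}
On a fixed small neighbourhood, $\Phi$ is $\frac14$-Lipschitz in each of $a_{i-1},a_{i+1}$. Both problems are thus contractions on a small ball for the supremum norm. They have unique small solutions $a^\infty$ and $a^{(n)}$, which are smooth in $P$ and $\tilde P$ by the implicit function theorem in $\ell^\infty$.

Let $\eta>0$ be small, and assume that $P$ and $\tilde P$ have heights in $[\eta,2\eta]$. By \eqref{eq:Phi}, all the $a_i$ are positive. Let $m_j$ be the supremum of the heights of the $A_i$ whose index is at distance at least $j$ from the ends. Then $m_0\leqslant2\eta$ and $m_{j+1}\leqslant Cm_j^2$. For small $\eta$ this gives
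\begin{equation}\label{eq:decay}
m_1=O(\eta^2),\qquad m_2=O(\eta^4),\qquad m_j\leqslant2^{-2^j}.
\end{equation}
The differences $e_i=|a^{(n)}_i-a^\infty_i|$, with $e_0=0$, satisfy $e_i\leqslant(e_{i-1}+e_{i+1})/4$ for $0<i<n$. Hence $e_1\leqslant e_n\leqslant2^{-2^n}$. Let $\beta_\infty(P)$ and $\beta_n(P,\tilde P)$ be the angles of elevation of $P$ in the two solutions. We obtain
\begin{equation}\label{eq:close}
\beta_n(P,\tilde P)=\beta_\infty(P)+O(2^{-2^n}).
\end{equation}
The function $\beta_\infty$ is smooth near $(-1,0)$. It vanishes at height $0$, and $d\beta_\infty=du$ at $(-1,0)$.

\medskip
\noindent\textit{Step 4: the table.} Choose a $C^\infty$ function $g$ on $[\eta,2\eta]$, with $\|g\|_{C^1}\leqslant\eta^2$, having the following property. For every large $n$, there are $2^{n^2}$ disjoint closed intervals $I_{n,k}$ such that $g=e^{-n^3}$ at the left endpoint of each of them, and $g=-e^{-n^3}$ at its right endpoint.

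To build $g$, take disjoint intervals $J_n\subset(\eta,2\eta)$ of length $2^{-n-1}\eta$, for $n\geqslant n_0$. On $J_n$, take a sine wave of amplitude $e^{-n^3}$ with $2^{n^2+2}$ periods, multiplied by a fixed rescaled cut-off equal to $1$ on the middle half of $J_n$. Its $C^r$ norm is $O(e^{-n^3}C_r^{n^2})$. So the sum of these functions is $C^\infty$, and it is small in $C^1$ if $n_0$ is large.

Define an arc $P(u)=(-1+\xi(u),u)$, for $u\in[\eta,2\eta]$, by the differential equation
\begin{equation}\label{eq:mirror}
\xi'(u)=\tan\beta_\infty(P(u))+g(u),\qquad\xi(\eta)=\eta^2/2 .
\end{equation}
Then $\xi'(u)=u+O(\eta^2)$ and $\xi''=1+O(\eta)$. The slope of the chord from $(\eta^2,\eta^4)$ to $(\eta,\eta^2/2)$ is $\eta/2+O(\eta^2)$, which lies strictly between $2\eta^2$ and $\xi'(\eta)$. Hence $\xi$ extends to a $C^\infty$ function on $[-\eta^2,2\eta]$, with $\xi''>0$, which equals $u^2$ for $|u|\leqslant\eta^2$.

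We now have two small convex arcs, namely $\{(-1+\xi(u),u)\}$ and $\{A^+(a)\mid|a|\leqslant\eta\}$. We complete them into a closed $C^\infty$ curve of positive curvature which surrounds the obstacle. This defines $Q$. By \eqref{eq:decay}, the points $A_1,\dots,A_{2n-1}$ of a solution of $(\mathrm I_n)$ lie on the parabolic parts of $\partial Q$. So any two points $P(u),P(\tilde u)$ with $u,\tilde u\in[\eta,2\eta]$ are joined by a billiard trajectory made of $4n$ flights, all of whose reflections are transversal.

\medskip
\noindent\textit{Step 5: horseshoes.} Fix a large $n$. Given a sequence $(u_j)_{j\in\bZ}$ in $\bigcup_kI_{n,k}$, join $P(u_j)$ to $P(u_{j+1})$ by this trajectory, for each $j$. Problem $(\mathrm I_n)$ is symmetric under time reversal. So the result is an orbit if and only if, for all $j$,
\[
R_j:=2\arctan\xi'(u_j)-\beta_n\big(P(u_j),P(u_{j-1})\big)-\beta_n\big(P(u_j),P(u_{j+1})\big)=0 .
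\]
By \eqref{eq:close} and \eqref{eq:mirror},
\[
R_j=(2+O(\eta))\,g(u_j)+O(2^{-2^n}).
\]
Since $2^{-2^n}$ is negligible compared with $e^{-n^3}$, the function $R_j$ is positive when $u_j$ is the left endpoint of some $I_{n,k}$ and negative when it is the right endpoint, whatever the values of $u_{j\pm1}$. By the Poincar\'e--Miranda theorem, for each periodic sequence $(k_j)$ the equations $R_j=0$ have a solution with $u_j\in I_{n,k_j}$. By compactness, this remains true for every sequence $(k_j)$.

The solutions define a compact set of transversal collisions, on which $T^{4n}$ is continuous and has the full shift on $2^{n^2}$ symbols as a factor. Hence $T$ has an invariant measure of entropy at least
\[
\frac{n^2\log2}{4n}=\frac{n\log 2}{4}.
\]
The flights have bounded length, so by Abramov's formula the entropies of the corresponding measures for the flow also tend to infinity. This proves Theorem~\ref{thm:example}. \qed

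\end{document}
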